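\documentclass[10pt]{amsart}
\usepackage{amsthm, amsfonts, amssymb, amsmath}
\usepackage{lmodern}
\usepackage[margin=3.5cm]{geometry}

\newcommand{\e}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cstar}{\mathrm{C^*}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\Lg}{\mathrm{Lg}}
\newcommand{\Un}{\mathrm{L}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tsr}{tsr}
\DeclareMathOperator{\csr}{csr}
\DeclareMathOperator{\gsr}{gsr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{prob}[thm]{Problem}

\begin{document}
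\title{K-stability for $\Cstar$-algebras of stable rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent We prove that a $\Cstar$-algebra of stable rank one with no finite-dimensional irreducible representations is K-stable; in particular, the homotopy groups of its unitary group are its K-groups. This applies to every infinite-dimensional simple $\Cstar$-algebra of stable rank one. For unital algebras, the condition on representations is also necessary. The proof goes through the connected stable rank. As a consequence, the algebra of continuous functions from any compact space to such a $\Cstar$-algebra has topological stable rank at most two.
\end{abstract}

\maketitle

\section{Introduction}
The K-groups of a $\Cstar$-algebra are the homotopy groups of its stable unitary group. Rieffel \cite{Rie87} discovered that stabilizing is sometimes unnecessary: for an irrational noncommutative torus, the unitary group of the algebra itself already has the right homotopy groups. Thomsen \cite{Tho91} called a $\Cstar$-algebra \emph{K-stable} if it behaves in this way, along with all its matrix algebras. K-stability has been established for non-elementary simple algebras of real rank zero and stable rank one, and for purely infinite simple algebras (Zhang \cite{Zha91}, \cite{Zha01}); for $\mathcal{Z}$-stable algebras (Jiang \cite{Jia97}); and for AF algebras without finite-dimensional representations (Seth and Vaidyanathan \cite{SV20}). Most recently, Evington, Hua, Schafhauser, Seth, Tikuisis and White \cite{EHS26} proved it for unital simple pure algebras whose quasitraces are traces. Simplicity alone is not enough, even for $\pi_0$, as shown by Villadsen \cite{Vil02} and Toms \cite{Tom26}.

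For $\pi_0$, the classical sufficient condition is stable rank one \cite[Thm.2.10]{Rie87}. Does stable rank one take care of the higher homotopy groups as well? Finite-dimensional representations have to be ruled out, as the algebra $\C$ shows. To our knowledge, the question has been open even for simple algebras. The theorems listed above depend on a rich supply of projections, or on comparison, and stable rank one provides neither. We answer the question affirmatively: \emph{a $\Cstar$-algebra of stable rank one which has no finite-dimensional irreducible representations is K-stable}. No simplicity, separability, nuclearity or unit is required.

Our point of view comes from Nica's study \cite{Nic11} of the \emph{homotopical} stable ranks, that is, the connected and the general stable rank. K-stability of $A$ is a statement about the spaces of unimodular tuples over $A$. When $A$ has stable rank one, it says that the connected stable rank of $C(S^d,A)$ is at most $2$ for all $d$. The gain in this translation is that the connected stable rank, unlike the topological one, survives extensions without loss. We may therefore cut $A$ into as many pieces as we like. Each piece is Morita equivalent to an algebra which fits into it many times over, and there we have room for a general position argument.

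The paper is arranged as follows. Section~\ref{unimodular} sets up unimodular elements in Hilbert modules. Section~\ref{position} contains the general position argument (Proposition~\ref{genpos}), which is the heart of the matter. In Section~\ref{range} we obtain a stable range in which the size of matrices is replaced by the dimension of irreducible representations (Theorem~\ref{irreps}). K-stability follows in Section~\ref{kstability} (Theorem~\ref{main}), together with its converse in the unital case (Theorem~\ref{converse}). Section~\ref{functions} is about the stable ranks of $C(X,A)$. Finally, Section~\ref{bundles} shows that bundles of projective modules over a simple algebra of stable rank one are classified by K-theory (Theorem~\ref{classification}).

Ordinarily, one bounds the homotopical stable ranks by the dimensional ones. Here the information also flows the other way. Once the spaces of unimodular elements are known to be contractible, a rescaling makes this fact local, and it follows that $C(X,A)$ has topological stable rank at most $2$ for every compact space $X$ (Theorem~\ref{tsr2}).

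\section{Conventions. Notations}
$\Cstar$-algebras need not be unital. Ideals are closed and two-sided, and irreducible representations are non-zero. We write $A^+$ for the algebra obtained by adjoining a new unit to $A$, whether or not $A$ has one already. Compact spaces are Hausdorff and non-empty.

For unital $A$, let $\Lg_m(A)$ be the set of \emph{unimodular} $m$-tuples, namely those which generate $A$ as a left ideal; equivalently, $\sum a_i^*a_i$ is invertible. Following Rieffel \cite{Rie83}, $\tsr A\leq n$ means that $\Lg_n(A)$ is dense in $A^n$; $\csr A\leq n$ means that $\Lg_m(A)$ is connected for all $m\geq n$; and $\gsr A\leq n$ means that $\GL_m(A)$ is transitive on $\Lg_m(A)$ for all $m\geq n$. For non-unital $A$, these ranks are those of $A^+$. Thus $A$ has \emph{stable rank one}, $\tsr A=1$, exactly when the invertibles are dense in $A^+$. This property passes to ideals, quotients, matrix algebras, hereditary subalgebras and Morita equivalent algebras (\cite{Rie83}, \cite{BP95}).

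Let $\G(A)$ be the group of invertible elements of $A^+$ lying in $1+A$. It deformation retracts onto its subgroup of unitaries, and it is isomorphic to $\GL_1(A)$ when $A$ is unital. The algebra $A$ is \emph{K-stable} if the inclusion $\G(\M_m(A))\to\G(\M_{m+1}(A))$ is a weak homotopy equivalence for every $m\geq 1$. We denote by
\[\kappa_j(A):\pi_j\G(A)\to\pi_j\G(A\otimes\K)=K_{j+1}(A)\qquad (j\geq 0)\]
the natural map. Three standard facts will be used.
\begin{itemize}
\item[(F1)] If $A$ is the closure of a directed union of $\Cstar$-subalgebras $A_\alpha$, then $\pi_j\G(A)=\varinjlim\pi_j\G(A_\alpha)$, and likewise for K-theory.
\item[(F2)] If $A$ is K-stable, then every $\kappa_j(A)$ is bijective. Stable algebras are K-stable.
\item[(F3)] The inclusion of a full corner induces an isomorphism in K-theory.
\end{itemize}
For (F1) and (F2) see \cite{Tho91}. Fact (F3) is Brown's \cite{Bro77} for $\sigma$-unital algebras, and follows by continuity in general.

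Hilbert modules are right modules, and $\K(M)$ is the algebra of compact operators on $M$. A Hilbert $D$-module $M$ \emph{contains $D^k$} if there are $D$-linear maps $\iota_1,\dots,\iota_k:D\to M$ with $\la\iota_i(d),\iota_j(d')\ra=\delta_{ij}\,d^*d'$. We do not ask that the resulting submodule be complemented.

A space is \emph{$n$-connected} if it is path-connected and its homotopy groups vanish in degrees up to $n$. A morphism of topological groups is \emph{$n$-connected} if it is bijective on $\pi_j$ for $j<n$ and onto on $\pi_n$. An open subset of a Banach space is contractible as soon as it is $n$-connected for all $n$ (Palais \cite{Pal66}).

\section{Unimodular elements}\label{unimodular}
\begin{defn}
Let $M$ be a Hilbert module over a $\Cstar$-algebra $D$. We put
\[\Un(D,M)=\big\{(a,\xi)\in(1+D)\times M:\; a^*a+\la\xi,\xi\ra\textrm{ is invertible in }D^+\big\},\]
with base point $\be=(1,0)$. For a $\Cstar$-algebra $A$ and $m\geq 2$, we put $\Un_m(A)=\Un(A,A^{m-1})$.
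\end{defn}

The set $\Un(D,M)$ is open in the affine Banach space $(1+D)\times M$, which we view inside the Hilbert $D^+$-module $D^+\oplus M$.

\begin{rem}\label{dictionary}
a) If $A$ is unital, then $\Un_m(A)$ can be identified with $\Lg_m(A)$. In general, $\Lg_m(A^+)=\GL_m(\C)\cdot\Un_m(A)$. Hence $\csr A\leq 2$ if $\Un_m(A)$ is connected for all $m\geq 2$, and $\tsr A\leq 2$ if $\Un_2(A)$ is dense in $(1+A)\times A$.

b) For compact $X$ we have $\Un_m(C(X,A))=C(X,\Un_m(A))$. In particular, $\Un_m(A)$ is $n$-connected if and only if $\Un_m(C(S^j,A))$ is connected for $0\leq j\leq n$.

c) If $B$ is a $\Cstar$-subalgebra of $A$, then $\Un_m(B)=\Un_m(A)\cap(\be+B^m)$ by spectral permanence.
\end{rem}

The algebra $\K(D\oplus M)$ consists of $2\times 2$ matrices with diagonal entries in $D$ and $\K(M)$, and off-diagonal entries in $M$ and its adjoint. It acts on $D^+\oplus M$, and the group $\G(\K(D\oplus M))$ preserves $\Un(D,M)$. For free modules, the next lemma is the fibration used by Corach and Larotonda \cite{CL86} and by Rieffel \cite{Rie87}.

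\begin{lem}\label{fibration}
The orbits of $\G(\K(D\oplus M))$, and of its identity component, are open in $\Un(D,M)$. The group $\G(\K(D\oplus M))$ acts transitively if $\Un(D,M)$ is connected, or if $\tsr D=1$. Whenever it acts transitively, $\Un(D,M)$ is $n$-connected if and only if the inclusion $\G(\K(M))\to\G(\K(D\oplus M))$ is $n$-connected.
\end{lem}

\begin{proof}
Let $x\in\Un(D,M)$. For $x'\in(1+D)\times M$, the operator
\[g(x'):\; z\mapsto z+(x'-x)\la x,x\ra^{-1}\la x,z\ra\]
lies in $1+\K(D\oplus M)$, takes $x$ to $x'$, and depends continuously on $x'$. It tends to $1$ as $x'\to x$. So the orbits are open, and the orbit map $g\mapsto g\be$ has local sections. In particular, the action is transitive if $\Un(D,M)$ is connected.

If $\tsr D=1$, then the invertibles are dense in $1+D$. Hence every orbit contains a point $(a,\xi)$ with $a$ invertible. This point is the image of $\be$ under $\bigl(\begin{smallmatrix}a&0\\ \xi&1\end{smallmatrix}\bigr)$, so the action is again transitive.

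For a transitive action, the orbit map is a principal bundle over $\Un(D,M)$ whose fibre is the stabilizer of $\be$. The stabilizer consists of the matrices $\bigl(\begin{smallmatrix}1&*\\ 0&g\end{smallmatrix}\bigr)$ with $g\in\G(\K(M))$, so it deformation retracts onto $\G(\K(M))$. The exact homotopy sequence gives the last assertion.
\end{proof}

Taking $D=A$ and $M=A^{m-1}$, we see that $A$ is K-stable if $\Un_m(A)$ is contractible for all $m\geq 2$. The converse holds when $\tsr A=1$.

The following lemma adapts two permanence properties of the connected stable rank. Its behavior under extensions is due to Nagy and to Sheu \cite{She87}, and its behavior under inductive limits is due to Nistor \cite{Nis86}. We follow the arguments in \cite[\S 11, \S 12]{Nic11}.

\begin{lem}\label{permanence}
Fix $m\geq 2$ and $n\geq 0$. The class of $\Cstar$-algebras $A$ for which $\Un_m(A)$ is $n$-connected is closed under extensions, and under closures of directed unions.
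\end{lem}

\begin{proof}
The functor $C(S^j,\,\cdot\,)$ preserves exact sequences and closures of directed unions. By Remark~\ref{dictionary} b), we may therefore assume $n=0$.

Let $I$ be an ideal of $A$ such that $\Un_m(I)$ and $\Un_m(A/I)$ are connected, and let $x\in\Un_m(A)$. By Lemma~\ref{fibration}, the image of $x$ in $\Un_m(A/I)$ equals $g\be$ for some $g$ in the identity component of $\G(\M_m(A/I))$. Lift $g$ to an element $\tilde g$ in the identity component of $\G(\M_m(A))$. Then $x$ is joined by a path to $\tilde g^{-1}x$. The latter lies in $\Un_m(I)$, so it is joined to $\be$.

If $A$ is the closure of a directed union of subalgebras $A_\alpha$, then the union of the sets $\Un_m(A_\alpha)$ is dense in $\Un_m(A)$, by Remark~\ref{dictionary} c). These sets all contain $\be$. If they are connected, then so is $\Un_m(A)$.
\end{proof}

\section{General position}\label{position}
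Throughout this section, $D$ has stable rank one. We start with two elementary observations.

\begin{lem}\label{dense}
For every $b\in D^+$, the set of $t\in D^+$ such that $1+bt$ is invertible is dense in $D^+$.
\end{lem}

\begin{proof}
It suffices to approximate an invertible element $t$. Pick $s$ arbitrarily close to $t^{-1}$, hence invertible, such that $s+b$ is invertible. Then $s^{-1}$ is close to $t$, and $1+bs^{-1}=(s+b)s^{-1}$ is invertible.
\end{proof}

\begin{lem}\label{oneside}
Let $h_1,h_2\in D$ satisfy $h_2h_1=h_1$ and $\|h_1\|\leq 1$. For every $\psi\in D$ and $\e>0$, there is $t\in D$ with $\|t\|<\e$ such that the pair $(\psi+h_2t,\,1-h_1)$ is unimodular over $D^+$.
\end{lem}

\begin{proof}
Take a scalar $\lambda>\|\psi\|$, so that $u=\psi+\lambda$ is invertible. By Lemma~\ref{dense}, there is $s\in D^+$ with $\|s\|<\e$ such that $1+u^{-1}h_2(s-\lambda h_1)$ is invertible. Multiplying on the left by $u$, we find that
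\[\psi+h_2s+\lambda(1-h_1)=(\psi+h_2sh_1)+(\lambda+h_2s)(1-h_1)\]
is invertible. So $t=sh_1$ has the required properties.
\end{proof}

For a free module, the next proposition is proved by a familiar argument: color the parameter space, and make each coordinate invertible on the set of one color (compare \cite{Rie83} and \cite{NOP01}). A submodule which is not complemented does not provide coordinates, and Lemma~\ref{oneside} is designed to get around this.

\begin{prop}\label{genpos}
Let $M$ be a Hilbert $D$-module containing $D^k$, and let $Y$ be a compact polyhedron of dimension at most $k$. Then every continuous map $Y\to(1+D)\times M$ is a uniform limit of continuous maps $Y\to\Un(D,M)$.
\end{prop}

\begin{proof}
Write the map as $(1+d,\xi)$, and let $\e>0$. Applying functional calculus to a suitable member of an approximate identity, we find positive contractions $h_0,h_1,h_2\in D$ such that
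\[h_1h_0=h_0,\qquad h_2h_1=h_1,\qquad \|h_0d(y)-d(y)\|<\e\quad(y\in Y).\]
Put $\psi_i(y)=\la\iota_i(h_2),\xi(y)\ra\in D$ for $1\leq i\leq k$. Consider the following conditions on a point $y\in Y$ and an element $t$:
\begin{itemize}
\item[($*_0$)] $t\in D^+$, and $1+h_0(d(y)+t)$ is invertible;
\item[($*_i$)] $t\in D$, and $(\psi_i(y)+h_2t,\,1-h_1)$ is unimodular $\quad(1\leq i\leq k)$.
\end{itemize}
By Lemmas~\ref{dense} and~\ref{oneside}, for every $y$ each of these conditions is met by some $t$ of norm less than $\e$. The conditions are open, so the same $k+1$ elements work throughout a neighborhood of $y$.

These neighborhoods cover $Y$. As $\dim Y\leq k$, we can write $Y=Y_0\cup\dots\cup Y_k$, where each $Y_i$ is a finite disjoint union of closed sets, each contained in one of the neighborhoods. Indeed, triangulate $Y$ finely, and let $Y_i$ be the union of the closed stars, in the second barycentric subdivision, of the barycenters of the $i$-simplices. Using bump functions with disjoint supports around the pieces of $Y_i$, we obtain continuous maps
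\[t_0:Y\to D^+,\qquad t_1,\dots,t_k:Y\to D\]
of norm less than $\e$, such that $t_i(y)$ satisfies ($*_i$) for all $y\in Y_i$. Define
\[a'=1+h_0(d+t_0),\qquad \xi'=\xi+\sum_{i=1}^k\iota_i(t_i).\]
Then $(a',\xi')$ maps $Y$ to $(1+D)\times M$, and it is within $(k+2)\e$ of $(1+d,\xi)$.

We check that $(a',\xi')$ takes values in $\Un(D,M)$. On $Y_0$, the element $a'$ is invertible. For $i\geq 1$, we have
\[(1-h_1)a'=1-h_1,\qquad \la\iota_i(h_2),\xi'\ra=\psi_i+h_2t_i,\]
the second equality because the maps $\iota_j$ have orthogonal ranges. The Cauchy--Schwarz inequality now gives
\[a'^*a'+\la\xi',\xi'\ra\;\geq\;(1-h_1)^2+(\psi_i+h_2t_i)^*(\psi_i+h_2t_i),\]
and the right-hand side is invertible on $Y_i$.
\end{proof}

\begin{cor}\label{connected}
If $M$ contains $D^k$, where $k\geq 1$, then $\Un(D,M)$ is $(k-1)$-connected.
\end{cor}

\begin{proof}
Let $f:S^j\to\Un(D,M)$ be continuous, with $0\leq j\leq k-1$. Extend $f$ to a map from the $(j+1)$-ball to the convex set $(1+D)\times M$, and approximate the extension by a map $f'$ into $\Un(D,M)$. If the approximation is close enough, then the linear homotopy from $f$ to the restriction of $f'$ stays in the open set $\Un(D,M)$. Hence $f$ is null-homotopic.
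\end{proof}

\section{The stable range}\label{range}
It is known from \cite{CL86} and \cite{Rie87} that $\kappa_j(\M_k(D))$ is bijective once $k$ is large compared with $j+\tsr D$. When $\tsr D=1$, it turns out to be enough that $\M_k(D)$ sit in the algebra as a full hereditary subalgebra. The strategy goes back to Bass's cancellation theorem \cite{Bas64}: a module with enough free rank is not affected by adding one more free summand.

\begin{thm}\label{module}
Let $D$ be a $\sigma$-unital $\Cstar$-algebra of stable rank one, and let $M$ be a Hilbert $D$-module containing $D^k$, where $k\geq 1$. Then $\kappa_j(\K(M))$ is bijective for $j<k-1$, and onto for $j=k-1$.
\end{thm}

\begin{proof}
The copy of $D^k$ in $M$ is countably generated. So $\K(M)$ is the closure of the directed union of the algebras $\K(M')$, where $M'$ runs over the countably generated closed submodules containing this copy. By (F1), we may assume that $M$ is countably generated.

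For every $r\geq 0$, the module $D^r\oplus M$ contains $D^k$. By Corollary~\ref{connected} and Lemma~\ref{fibration}, the inclusion
\[\G(\K(D^r\oplus M))\to\G(\K(D^{r+1}\oplus M))\]
is $(k-1)$-connected. Put $S=\K(\ell^2(D)\oplus M)$. Letting $r\to\infty$ and using (F1), we see that $\G(\K(M))\to\G(S)$ is $(k-1)$-connected.

Kasparov's stabilization theorem \cite{Kas80} says that $\ell^2(D)\oplus M\simeq\ell^2(D)$. Thus $S\simeq D\otimes\K$, and $\kappa_j(S)$ is bijective for all $j$ by (F2). Since $M$ contains $D$, the corner $\K(M)$ is full in $S$, so its inclusion induces an isomorphism in K-theory by (F3). The naturality of $\kappa_j$ finishes the proof.
\end{proof}

\begin{rem}
Theorem~\ref{module} has no analogue for $\tsr D=2$, however large $k$ may be. A unital properly infinite algebra $A$ has a full hereditary subalgebra $D\simeq A\otimes\K$, and $\tsr D\leq 2$ by \cite[Thm.6.4]{Rie83}. The module $M=\overline{AD}$ contains $D^k$ for every $k$, and $\K(M)=A$. Yet $\kappa_0(A)$ need not be injective \cite{PI26}.
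\end{rem}

To produce modules of this kind we use Glimm's lemma (see \cite[Prop.4.10]{KR00}): if a $\Cstar$-algebra $Q$ has an irreducible representation of dimension at least $k$, then there is a non-zero $*$-morphism $C_0(0,1]\otimes\M_k(\C)\to Q$. Its image may generate only a small ideal, and this is where Lemma~\ref{permanence} comes in.

\begin{thm}\label{irreps}
Let $A$ be a $\Cstar$-algebra of stable rank one whose irreducible representations all have dimension at least $k$, where $k\geq 1$. Then $\Un_m(A)$ is $\big(k(m-1)-1\big)$-connected for every $m\geq 2$.
\end{thm}

\begin{proof}
Fix $m$, and put $n=k(m-1)-1$. Call a $\Cstar$-algebra $E$ \emph{good} if $\Un_m(E)$ is $n$-connected. The zero algebra is good, so Lemma~\ref{permanence} and Zorn's lemma provide an ideal $I$ of $A$ which is maximal among the good ideals. Suppose that $Q=A/I$ is non-zero. We will find a non-zero good ideal $E$ of $Q$. Its preimage in $A$ is then good, by Lemma~\ref{permanence}, and this contradicts the choice of $I$.

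Let $\phi:C_0(0,1]\otimes\M_k(\C)\to Q$ be a non-zero $*$-morphism. Put $x_i=\phi(\mathrm{id}\otimes e_{i1})$ and $a=x_1$, where the $e_{ij}$ are the matrix units. Then $a$ is positive and non-zero, and $x_i^*x_j=\delta_{ij}a^2$. Define
\[E=\overline{\mathrm{span}}\,QaQ,\qquad D=\overline{aQa},\qquad M=\overline{Qa}.\]
The algebras $E$ and $D$ have stable rank one, and $D$ is $\sigma$-unital. The left ideal $M$ is a Hilbert $D$-module with $\K(M)=E$. As $aD$ is dense in $D$, the formula $\iota_i(ad)=x_id$ defines maps $\iota_i:D\to M$, which show that $M$ contains $D^k$.

Consequently $\M_r(E)=\K(M^r)$, and $M^r$ contains $D^{kr}$. We apply Theorem~\ref{module} twice. With $r=m-1$, the map $\kappa_j(\M_{m-1}(E))$ is bijective for $j<n$ and onto for $j=n$. With $r=m$, the map $\kappa_j(\M_m(E))$ is bijective for $j\leq km-2$, hence for $j\leq n$. The corner inclusion $\M_{m-1}(E)\to\M_m(E)$ induces an isomorphism in K-theory. It follows that $\G(\M_{m-1}(E))\to\G(\M_m(E))$ is $n$-connected. By Lemma~\ref{fibration}, $E$ is good.
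\end{proof}

The range in Theorem~\ref{irreps} is optimal up to a factor of about $2$. Indeed, $\Un_m(\M_k(\C))$ is homotopy equivalent to a Stiefel manifold whose first non-zero homotopy group is in degree $2k(m-1)+1$. We have not determined the best range.

\begin{prob}
Under the hypotheses of Theorem~\ref{irreps}, is $\Un_m(A)$ always $\big(2k(m-1)-1\big)$-connected?
\end{prob}

\section{K-stability}\label{kstability}
We can now prove the main result.

\begin{thm}\label{main}
Let $A$ be a $\Cstar$-algebra of stable rank one with no finite-dimensional irreducible representations. Then $\Un_m(A)$ is contractible for every $m\geq 2$, and $A$ is K-stable. In particular, the natural maps give isomorphisms
\[\pi_j\G(A)\simeq\left\{\begin{array}{ll}K_1(A)&\textrm{ if $j$ is even,}\\ K_0(A)&\textrm{ if $j$ is odd.}\end{array}\right.\]
\end{thm}

\begin{proof}
Theorem~\ref{irreps} applies for every $k$, so $\Un_m(A)$ is contractible. K-stability follows from Lemma~\ref{fibration}, and the last assertion from (F2) and Bott periodicity.
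\end{proof}

\begin{cor}\label{simple}
Every infinite-dimensional simple $\Cstar$-algebra of stable rank one is K-stable.
\end{cor}

In the unital case, the hypothesis on representations is necessary. The obstruction is rational, as it is for AF algebras in \cite{SV20}.

\begin{thm}\label{converse}
For a unital $\Cstar$-algebra $A$ of stable rank one, the following are equivalent:
\begin{itemize}
\item[a)] $A$ has no finite-dimensional irreducible representations;
\item[b)] $A$ is K-stable;
\item[c)] $\csr C(S^d,A)\leq 2$ for all $d\geq 0$;
\item[d)] $\csr C(S^d,A)$ is bounded as a function of $d$.
\end{itemize}
\end{thm}

\begin{proof}
Theorem~\ref{main} shows that a) implies b). Lemma~\ref{fibration} and Remark~\ref{dictionary} show that b) implies c), and c) trivially implies d).

Assume d). Then there is $r\geq 1$ such that $\Un_m(A)$ is contractible for all $m>r$. By Lemma~\ref{fibration}, $\GL_r(A)\to\GL_m(A)$ is a weak homotopy equivalence for all $m>r$. Suppose that there is a unital $*$-morphism $A\to\M_n(\C)$, and take $m>rn$. The composite
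\[\GL_m(\C)\to\GL_m(A)\to\GL_{mn}(\C)\]
is $g\mapsto g\otimes 1_n$. On $\pi_{2m-1}$, it induces multiplication by $n$ from $\Z$ to $\Z$. On the other hand, every class in $\pi_{2m-1}\GL_m(A)$ comes from $\GL_r(A)$. Its image in $\pi_{2m-1}\GL_{mn}(\C)$ therefore comes from $\pi_{2m-1}\GL_{rn}(\C)$, which is a finite group because $m>rn$. This contradiction proves a).
\end{proof}

\begin{rem}
Without a unit, b) does not imply a): the cone $C_0(0,1]$ is K-stable. The correct statement is that an algebra of stable rank one satisfies a) if and only if all its quotients are K-stable. Indeed, a) passes to quotients, while $\M_n(\C)$ is not K-stable.
\end{rem}

\begin{rem}
Lin \cite{Lin25} proved that a finite, $\sigma$-unital, simple, pure $\Cstar$-algebra has stable rank one. Hence Corollary~\ref{simple} contains the finite case of the K-stability theorem in \cite{EHS26}. It removes the assumption on quasitraces from that case, and it weakens pureness to stable rank one.
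\end{rem}

\begin{ex}
Unital simple AH algebras with diagonal connecting maps have stable rank one (Elliott, Ho and Toms \cite{EHT09}), so the infinite-dimensional ones are K-stable. They include Villadsen's algebras with perforated $K_0$-group \cite{Vil98}, which are not pure. For algebras given by such an explicit inductive system, direct arguments may well be available, and we claim no priority in these special cases; see \cite{CT26} for recent work on the structure of Villadsen algebras.
\end{ex}

\begin{ex}
For a free minimal action of $\Z^d$, $d\geq 1$, on a compact metric space $X$, the crossed product $C(X)\rtimes\Z^d$ has stable rank one (Li and Niu \cite{LN20}). It is therefore K-stable, whatever the mean dimension of the action.
\end{ex}

\begin{ex}
The reduced $\Cstar$-algebra of a non-amenable discrete group has no finite-dimensional irreducible representations. So it is K-stable whenever it has stable rank one. This applies to the $\Cstar$-simple topological full groups treated by Kerr and Petrakos \cite{KP26}.
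\end{ex}

The last two sections rely on the following module version of Theorem~\ref{main}. Note that there is no restriction on the representations of $D$.

\begin{cor}\label{contractible}
Let $D$ have stable rank one, and let $M$ be a full Hilbert $D$-module such that $\K(M)$ has no finite-dimensional irreducible representations. Then $\Un(D,M)$ is contractible.
\end{cor}

\begin{proof}
The algebras $\K(M)$ and $\K(D\oplus M)$ are Morita equivalent to $D$, so they have stable rank one. The first is a full corner of the second. An irreducible representation of the second thus restricts, on a subspace, to an irreducible representation of the first, and so it is infinite-dimensional. Hence Theorem~\ref{main} applies to both algebras. Together with (F3), it shows that $\G(\K(M))\to\G(\K(D\oplus M))$ is a weak homotopy equivalence. Now use Lemma~\ref{fibration}.
\end{proof}

\section{Function algebras}\label{functions}
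In this section, $A$ is a non-zero $\Cstar$-algebra of stable rank one with no finite-dimensional irreducible representations, and $X$ is an arbitrary compact space.

\subsection{The homotopical stable ranks}
Nica \cite[\S 5]{Nic11} computed the connected and the general stable rank of $C(S^d)$; both grow like $d/2$. Vaidyanathan \cite{Vai17} went on to study these ranks for function algebras with noncommutative coefficients. With coefficients in $A$, the growth disappears.

\begin{thm}\label{homotopical}
The algebra $C(X,A)$ is K-stable, and $\csr C(X,A)\leq 2$. If $A$ is unital, then
\[\gsr C(X,A)=1,\qquad \csr C(X,A)=\left\{\begin{array}{ll}1&\textrm{ if $K_1(C(X,A))=0$,}\\ 2&\textrm{ otherwise.}\end{array}\right.\]
\end{thm}

\begin{proof}
Put $B=C(X,A)$. For $m\geq 2$, the space $\Un_m(B)=C(X,\Un_m(A))$ is contractible by Theorem~\ref{main}. So $B$ is K-stable, and $\csr B\leq 2$.

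Let $A$ be unital. Then $A$ is finite, hence so is $B$; that is, $\Lg_1(B)=\GL_1(B)$. Since $\gsr B\leq\csr B\leq 2$, we get $\gsr B=1$. Also, $\csr B=1$ if and only if $\GL_1(B)$ is connected, and $\pi_0\GL_1(B)\simeq K_1(B)$ by K-stability.
\end{proof}

\subsection{The topological stable rank}
Nagisa, Osaka and Phillips \cite{NOP01} proved that $\tsr C(X,B)\leq\tsr B+\dim X$ for every $\Cstar$-algebra $B$, and that $\tsr C([0,1]^2,B)\geq 2$ when $B$ is unital. We show that the upper bound for $A$ does not depend on $X$. The main step is a local form of contractibility.

\begin{lem}\label{local}
Let $x\in\Un_2(A)$ and $0<\e<1/5$. Every continuous map $f:S^j\to\Un_2(A)$ with $\|f-x\|<\e$ extends to a continuous map $F$ from the $(j+1)$-ball to $\Un_2(A)$ with $\|F-x\|\leq 25\e$.
\end{lem}

\begin{proof}
We regard pairs as columns. It suffices to show that $f$ is null-homotopic through maps into $\Un_2(A)$ which stay within $25\e$ of $x$.

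\emph{Step 1: normalizing $x$.} Write $x=wa$, where $a=(x^*x)^{1/2}\in 1+A$ and $w\in\Un_2(A)$ satisfies $w^*w=1$. By Lemma~\ref{fibration}, $w$ is the first column of some $g\in\G(\M_2(A))$. A column operation makes the second column of $g$ orthogonal to $w$. Normalizing that column, we get a unitary $u\in\G(\M_2(A))$ with $u\be=w$. After multiplying on the left by $u^*$, we may assume that $x=(a,0)$ with $a$ positive and invertible.

Let $\gamma,\eta:[0,\infty)\to[0,1]$ be continuous functions such that $\gamma=1$ on $[0,2\e]$ and $\gamma=0$ on $[3\e,\infty)$, while $\eta=1$ on $[0,3\e]$ and $\eta=0$ on $[4\e,\infty)$. Put
\[c=\gamma(a),\qquad h=\eta(a),\qquad r=(5\e-a)_+,\qquad b=a+r.\]
As $5\e<1$, the elements $c,h,r$ lie in $A$. Let $D=\overline{rAr}$ and $M=\overline{Ar}$. Then $c,h,r\in D$ and $c(1-h)=0$. The element $b\in 1+A$ is invertible. Since $rb=5\e r$, we have
\begin{equation}\label{scale}
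\xi b=5\e\,\xi\qquad(\xi\in M).
\end{equation}

\emph{Step 2: localizing on the right.} Write $f=x+y$. For $0\leq t\leq 1$, consider the matrix-valued function $g_t=1+t\,y\,a^{-1}(1-c)\,\be^*$. We have $\|g_t-1\|\leq 1/2$ and $g_tx=x+ty(1-c)$. So
\[g_t^{-1}f=x+g_t^{-1}y\big(1-t(1-c)\big)\]
is a homotopy in $\Un_2(A)$ which stays within $2\e$ of $x$. It ends at $f_1=(a+z_1c,\,z_2c)$, where $z=(z_1,z_2):S^j\to A^2$ has norm at most $2\e$.

\emph{Step 3: localizing on the left.} Put $\nu=a^{-1}(1-h)z_1c$. Then $c\nu=0$, hence $\nu^2=0$, and $1+t\nu$ is invertible for all $t$. Let $f_2=(a+hz_1c,\,z_2c)$. We have
\[f_2\,(1+t\nu)=\big(a+hz_1c+t(1-h)z_1c,\;z_2c\big),\]
which equals $f_1$ for $t=1$. So this is a homotopy in $\Un_2(A)$ between $f_2$ and $f_1$. It also stays within $2\e$ of $x$.

\emph{Step 4: rescaling.} By \eqref{scale}, $f_2=f_3\,b$, where
\[f_3=\be+\tfrac{1}{5\e}\,(hz_1c-r,\;z_2c).\]
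The map $f_3$ takes values in $\Un(D,M)$, and $\|f_3\|\leq 3$. The module $M$ is full over $D$. Moreover, $\K(M)$ is the ideal of $A$ generated by $r$, so it has no finite-dimensional irreducible representations. By Corollary~\ref{contractible}, $f_3$ extends to a map $F_3$ from the ball to $\Un(D,M)$.

Let $\rho(s)=\min\{1,3/s\}$. Multiplying $F_3$ on the right by $\rho(\la F_3,F_3\ra^{1/2})\in\G(D)$ does not change it on the sphere. We may therefore assume that $\|F_3\|\leq 3$. Then $F_3\,b$ extends $f_2$, and takes values in $\Un_2(A)$. Using \eqref{scale} again, we obtain
\[\|F_3\,b-x\|=\|\be\,r+5\e(F_3-\be)\|\leq 5\e+20\e=25\e.\qedhere\]
\end{proof}

The passage from local connectivity to approximation is a standard induction over skeleta.

\begin{thm}\label{tsr2}
We have $\tsr C(X,A)\leq 2$. Equality holds if $A$ is unital and $X$ contains a copy of $[0,1]^2$.
\end{thm}

\begin{proof}
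By Remark~\ref{dictionary}, we have to approximate a continuous map $f:X\to(1+A)\times A$ by maps into $\Un_2(A)$. A finite partition of unity approximates $f$ by a map which factors through a simplex. So we may assume that $X$ is a simplex, say of dimension $d$.

Put $C_0=1$ and $C_{i+1}=25(C_i+2)+2$, and let $\delta>0$ satisfy $(C_d+2)\delta<1/5$. Triangulate $X$ so that $f$ varies by less than $\delta$ on each simplex. We construct a map $f'$ into $\Un_2(A)$ such that $\|f'-f\|<C_i\delta$ on the $i$-skeleton. On the vertices this is possible because $\tsr A=1$. Suppose that $f'$ is defined on the $i$-skeleton, and let $\sigma$ be an $(i+1)$-simplex with a vertex $v$. On the boundary of $\sigma$ we have $\|f'-f'(v)\|<(C_i+2)\delta$. Lemma~\ref{local} extends $f'$ over $\sigma$, within $25(C_i+2)\delta$ of $f'(v)$. Hence $\|f'-f\|<C_{i+1}\delta$ on $\sigma$. In the end $\|f'-f\|<C_d\delta$ on $X$, and $\delta$ can be taken arbitrarily small.

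The second assertion follows from the lower bound of \cite{NOP01}, since the topological stable rank does not increase in quotients.
\end{proof}

\begin{rem}
If a $\Cstar$-algebra $B$ has a quotient $\M_n(\C)$, then the formulas of \cite[Prop.1.7, Thm.6.1]{Rie83} give $\tsr C([0,1]^d,B)\geq\lceil\lfloor d/2\rfloor/n\rceil+1$. So for an algebra $B$ of stable rank one, unital or not, the sequence $\tsr C([0,1]^d,B)$ either grows linearly or never exceeds $2$. The first case occurs exactly when $B$ has a finite-dimensional irreducible representation.
\end{rem}

\section{Bundles of projective modules}\label{bundles}
Vector bundles over a compact space are classified by K-theory only when their rank is large compared with the dimension of the space. We show that no such restriction is needed if the scalars are replaced by an infinite-dimensional simple algebra of stable rank one. Projective modules are finitely generated throughout.

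\begin{thm}\label{classification}
Let $A$ be a unital, simple, infinite-dimensional $\Cstar$-algebra of stable rank one. Let $X$ be a compact connected space, and let $x_0\in X$. Then $P\mapsto[P]$ is a bijection between:
\begin{itemize}
\item[$\cdot$] the isomorphism classes of non-zero projective $C(X,A)$-modules;
\item[$\cdot$] the elements of $K_0(C(X,A))$ whose value at $x_0$ is the class of a non-zero projective $A$-module.
\end{itemize}
\end{thm}

\begin{proof}
Put $B=C(X,A)$. A projective $B$-module $P$ is the module of sections of a locally trivial bundle of Hilbert $A$-modules $P_x$. The fibres are mutually isomorphic, as $X$ is connected. Call an element $\xi$ of $P$, or of $P_x$, unimodular if $\la\xi,\xi\ra$ is invertible. This is the case precisely when $\xi$ is a basis for a free direct summand. We claim:
\begin{itemize}
\item[($\dagger$)] If $P_{x_0}\simeq A\oplus N$ with $N\neq 0$, then the space of unimodular elements of $P$ is non-empty and connected.
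\end{itemize}
Indeed, this is the space of sections of a locally trivial bundle over $X$ with fibre $\Un(A,N)$. The module $N$ is full, and $\K(N)$ is simple and infinite-dimensional. So the fibre is contractible, by Corollary~\ref{contractible}. Such a bundle has a section, which is unique up to homotopy (Dold \cite{Dol63}).

We prove injectivity. If $[P]=[Q]$, then $B^r\oplus P\simeq B^r\oplus Q$ for some $r$. By induction, it suffices to show that $B\oplus P\simeq B\oplus Q$ implies $P\simeq Q$ when $P\neq 0$. Let $\xi\in B\oplus P$ correspond to $(1,0)\in B\oplus Q$. By ($\dagger$) and Lemma~\ref{fibration}, some automorphism of $B\oplus P$ takes $\xi$ to $(1,0)$. Therefore $Q\simeq(B\oplus P)/\xi B\simeq P$.

We prove surjectivity. Write the given class as $[P]-r[B]$, and its value at $x_0$ as $[N]$ with $N\neq 0$. Projective modules over an algebra of stable rank one satisfy cancellation, so $P_{x_0}\simeq A^r\oplus N$. If $r\geq 1$, then ($\dagger$) gives $P\simeq B\oplus P'$, and the class equals $[P']-(r-1)[B]$. After $r$ such steps, the class is represented by a module with fibre $N$.
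\end{proof}

\end{document}
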